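\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\e}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\abs}[1]{\left\vert{#1}\right\vert}
\newcommand{\norm}[1]{\left\Vert#1\right\Vert}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sing}{Sing}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diver}{div}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\begin{document}

\begin{abstract}
Without minimality, the energy of harmonic maps can concentrate at the boundary even when the Dirichlet data are smooth. Known a priori estimates exclude this by assuming that the target carries no harmonic two-sphere. We show that the curvature of the boundary can replace every assumption on the target. In dimension $n\geq 3$, a uniform gradient estimate holds near each boundary point at which the $n-2$ smallest principal curvatures have positive sum. It fails, for maps into $\mathbb S^2$, near each point at which this sum is negative. The estimate also holds for all critical points of Ginzburg-Landau type functionals, uniformly in the small parameter. In convex domains with positive curvature it requires no energy bound, and weak convergence to a stationary harmonic map is automatically strong. The proof combines a splitting of the solution relative to the target with a differential inequality for the mean distance of the energy to the boundary.
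\end{abstract}

\title[Boundary estimates for harmonic maps]{On boundary estimates for harmonic maps and critical points of singular perturbation functionals}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}\label{s:intro}

Let $\Omega\subset\R^n$, $n\geq3$, be a smooth bounded domain with exterior unit normal $\nu$, and let $d=\dist(\cdot,\p\Omega)$. We study the boundary behavior of critical points of
\begin{equation}\label{E}
E_\e(u)=\int_\Omega e_\e(u),\qquad e_\e(u)=\frac12\abs{\nabla u}^2+\frac1{\e^2}f(u),
\end{equation}
and of harmonic maps into the vacuum $\N=\{f=0\}$, under a Dirichlet condition $u=g$ with values in $\N$. The potential $f\colon\R^k\to[0,\infty)$ is smooth and satisfies:
\begin{itemize}
\item[(f1)] $\N$ is a smooth closed submanifold of $\R^k$, and $\nabla^2f(z)$ is positive definite on $(T_z\N)^\perp$ for every $z\in\N$.
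\item[(f2)] $\nabla f(z)\cdot z\geq0$ for all large $\abs z$.
\end{itemize}
Assumption (f2) is needed only in Theorem~\ref{thm:global}. By Nash's theorem, every closed Riemannian manifold is the vacuum of such a potential.

Minimizing harmonic maps are regular near the boundary, whatever the target \cite{SU}. Lin \cite{Lin} asked under which conditions the gradient of a non-minimizing harmonic map can be bounded in terms of its energy and its boundary data. He proved such a bound near the boundary when $\N$ carries no nonconstant harmonic two-sphere \cite[Theorem~B]{Lin}, and showed by an example on a half-ball that some assumption is needed. His theorem leaves out, among others, the targets $\mathbb S^2$ and $\R P^2$ of liquid crystal theory. Our goal is to determine at which boundary points the bound holds for \emph{every} target. The answer is given by the sign of
\[
\K=\kappa_1+\dots+\kappa_{n-2},
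\]
where $\kappa_1\leq\dots\leq\kappa_{n-1}$ are the principal curvatures of $\p\Omega$, positive when $\Omega$ is a ball.

We treat harmonic maps as the case $\e=0$, reading $\e^{-2}f(u)$ as $0$. Set
\[
T_\e(u)=e_\e(u)I-\nabla u\otimes\nabla u,\qquad(\nabla u\otimes\nabla u)_{ij}=\p_iu\cdot\p_ju.
\]
Let $U\subset\R^n$ be open and $g\in C^2(\p\Omega\cap U;\N)$. An \emph{$\e$-solution in $U$} is a map $u\in H^1\cap L^\infty(\Omega\cap U;\R^k)$ with trace $g$ on $\p\Omega\cap U$ such that:
\begin{itemize}
\item if $\e\in(0,1]$, then $\Delta u=\e^{-2}\nabla f(u)$ in $\Omega\cap U$;
\item if $\e=0$, then $u$ is a weakly harmonic map into $\N$, and
\begin{equation}\label{statio}
\int_\Omega T_\e(u):\nabla X\geq-\frac12\int_{\p\Omega}\omega\abs{\nabla_{\p\Omega}g}^2
\end{equation}
for all $X\in C_c^\infty(U;\R^n)$ and $0\leq\omega\in C_c(U)$ with
\begin{equation}\label{inward}
\abs X^2\leq-\omega\,X\cdot\nu\quad\text{on }\p\Omega.
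\end{equation}
\end{itemize}

\begin{rem}
Inequality \eqref{statio} is a form of stationarity up to the boundary, in the spirit of \cite{Scheven}. It arises by pushing $u$ inwards along the flow of $X$ and filling the layer left behind with the boundary values. It holds for every smooth harmonic map, and for every stationary one that is Lipschitz near $\p\Omega$ (see Section~\ref{s:monot}). Some such condition is necessary: Poon \cite{Poon} found a harmonic map $B^3\to\mathbb S^2$, smooth inside and equal to the identity on $\p B^3$, which is singular at a boundary point.
\end{rem}

Our main result is the following.

\begin{thm}\label{thm:main}
Assume \emph{(f1)}. Let $x_0\in\p\Omega\cap U$ satisfy $\K(x_0)>0$, and let $\Lambda>0$. There exist $r,C>0$, depending only on $\Omega,U,x_0,f,\Lambda$, such that for all $\e\in[0,1]$, every $\e$-solution in $U$ with
\begin{equation}\label{Lambda}
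\int_{\Omega\cap U}e_\e(u)+\norm u_{L^\infty}+\norm g_{C^2}\leq\Lambda
\end{equation}
satisfies
\[
e_\e(u)\leq C\quad\text{in }\Omega\cap B_r(x_0).
\]
\end{thm}

In particular a $0$-solution is Lipschitz near $x_0$, hence smooth there if $g$ is. The next result applies, for example, to every convex domain with positive principal curvatures. We write $\sing(u)$ for the set of points of $\Omega$ near which $u$ is not smooth.

\begin{thm}\label{thm:global}
Assume \emph{(f1)--(f2)}, and that $\K>0$ and $x\cdot\nu>0$ on $\p\Omega$. Let $U=\R^n$.
\begin{itemize}
\item[(i)] There exist $\delta_0,C>0$, depending only on $\Omega$, $f$ and a bound for $\norm g_{C^2}$, such that every $\e$-solution, $\e\in[0,1]$, satisfies
\[
E_\e(u)\leq C\qquad\text{and}\qquad e_\e(u)\leq C\ \text{ in }\Omega\cap\{d<\delta_0\}.
\]
\item[(ii)] Let $u_j$ be $\e_j$-solutions with boundary data bounded in $C^2$, where $0\leq\e_j\to0$. If $u_j$ converges weakly in $H^1$ to a stationary harmonic map $u_\star$, then it converges strongly in $H^1$ and locally uniformly in $\overline\Omega\setminus\sing(u_\star)$.
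\end{itemize}
\end{thm}

The curvature condition is sharp in every dimension.

\begin{thm}\label{thm:sharp}
Suppose that $\K(x_0)<0$, or that $\p\Omega$ is flat near $x_0$. Then there exist a ball $U$ centered at $x_0$ and smooth harmonic maps $u_j\colon U\to\mathbb S^2$ of bounded energy, which converge to a constant in $C^2(\p\Omega\cap U)$, such that $\abs{\nabla u_j(x_j)}\to\infty$ for some points $x_j\in\Omega$ tending to $x_0$.
\end{thm}

The flat case is Lin's observation \cite[Section~4]{Lin}. Let us compare the positive results with earlier work. For stationary harmonic maps, Wang \cite{Wang} proved partial regularity at the boundary assuming a monotonicity inequality. Scheven \cite{Scheven} did so under a variational condition, and obtained full boundary regularity for targets without harmonic two-spheres. For $\e>0$, uniform convergence of minimizers away from $\sing(u_\star)$ was proved for the Landau-de Gennes potential in \cite{MZ,NZ}, and for general potentials by Contreras, Lamy and Rodiac \cite{CLR}. Recently Ignat, Nguyen, Slastikov and Zarnescu \cite{INSZ} obtained estimates up to the boundary for critical points, for radial and possibly degenerate potentials, assuming that the energies converge to that of a continuous limit. In all the results known to us, concentration at the boundary is ruled out by minimality or by a hypothesis on the target, the range or the energy. Theorem~\ref{thm:main} rules it out for arbitrary targets and arbitrary bounded energy.

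Our starting point is the key observation of \cite{CLR}, which builds on \cite{CL}. If $u$ is split into its projection onto $\N$ and a normal part, then both parts obey linear differential inequalities whose source is the energy density. In \cite{CLR} this gives a boundary estimate when the energy is small. Here we use it when the energy is large and converges to a singular measure $\mu$.

The condition $\K>0$ and our function $\phi$ below come from White's maximum principle for stationary $(n-2)$-varifolds \cite{White}. That principle does not apply directly, because the limit map and the defect measure are only stationary as a pair \cite{LT,DLL}, and their stress tensor has no sign. We work instead with the first moment $h(\rho)\approx\rho^{2-n}\int_{B_\rho(x_0)}d\,d\mu$. The proof has two main parts.
\begin{itemize}
\item An identity for $h'$. The curvature contributes a negative term of order $\rho$ if $\mu$ has positive density at $x_0$. The only dangerous term is the first moment of the error in the monotonicity formula.
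\item A bound showing that this term is a small fraction of $h$. We construct a function $V$, of size $h$ in $L^p(\mu)$ for some $p>1$, such that concentration occurs only at heights $d\lesssim V$. Above these heights the linear inequalities and the Green function control the energy.
\end{itemize}
Together they force $h$ to become negative, which is absurd. The method does not decide the case of general points with $\K=0$.

Section~\ref{s:monot} contains the monotonicity formula and Section~\ref{s:estim} the small energy estimate; both adapt known arguments. The first moment is studied in Section~\ref{s:height}. Theorems~\ref{thm:main} and~\ref{thm:global} are proved in Section~\ref{s:proof}, and Theorem~\ref{thm:sharp} in Section~\ref{s:sharp}.

\section{Monotonicity formula}\label{s:monot}

In Sections~\ref{s:monot}--\ref{s:height} we take $x_0=0$ and write $B_r=B_r(0)$. All solutions satisfy \eqref{Lambda}. The positive constants $c,C$ depend only on the data in Theorem~\ref{thm:main}. So does the small radius $r_0\in(0,1)$, which satisfies $B_{3r_0}\subset U$. We put $r_1=r_0/6$.

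We first check \eqref{statio} for $\e>0$. By elliptic regularity $u$ is smooth inside and locally $W^{2,q}$ up to $\p\Omega\cap U$ for all $q<\infty$, and $\diver T_\e(u)=0$. On $\p\Omega$ we have $f(u)=0$, and we write $X=X^\top-\xi\nu$. By \eqref{inward}, $\xi>0$ wherever $X\neq0$. Hence
\begin{align*}
\int_\Omega T_\e(u):\nabla X&=\int_{\p\Omega}\Big(\frac\xi2\abs{\p_\nu u}^2-\p_\nu u\cdot\p_{X^\top}g-\frac\xi2\abs{\nabla_{\p\Omega}g}^2\Big)\\
&\geq-\frac12\int_{\p\Omega\cap\{X\neq0\}}\frac{\abs X^2}{\xi}\abs{\nabla_{\p\Omega}g}^2,
\end{align*}
which gives \eqref{statio}. The same computation applies to stationary harmonic maps that are Lipschitz near the boundary.

We need the monotonicity formula both for solutions and for their limits. Let $\mu$ be a nonnegative measure on $U$, carried by $\overline\Omega$, with mass at most $\Lambda$. Let $S$ be a measure with values in the nonnegative symmetric matrices. We call $(\mu,S)$ \emph{admissible} if $P:=\mu-\frac12\tr S\geq0$ and $T:=\mu I-S$ satisfies
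\begin{equation}\label{adm}
\int\nabla X:dT\geq-\frac{\Lambda^2}2\int_{\p\Omega}\omega
\end{equation}
for all $X,\omega$ as in \eqref{inward}. Each solution defines an admissible pair $(e_\e(u)\,dx,\nabla u\otimes\nabla u\,dx)$, and weak-$*$ limits of admissible pairs are admissible. Note that $\abs T\leq C\mu$ and $\tr T=(n-2)\mu+2P$. Using $\pm X$ and $\omega=0$ we also get
\begin{equation}\label{zero}
\int\nabla X:dT=0\quad\text{if }X=0\text{ on }\p\Omega.
\end{equation}

Fix a smooth nonincreasing function $\beta$ with $\beta=1$ on $[0,1/2]$ and $\beta=0$ on $[1,\infty)$. Given a center $y$ and a radius $\rho$, set
\begin{gather*}
b=\beta(\abs{x-y}/\rho),\qquad\tilde b=\rho\,\p_\rho b\geq0,\qquad\hat r=\frac{x-y}{\abs{x-y}},\\
\Phi_y(\rho)=\rho^{2-n}\int b\,d\mu,\qquad Q_{y,\rho}=2b\,P+\tilde b\,S\hat r\cdot\hat r.
\end{gather*}
The measure $Q_{y,\rho}$ is carried by $B_\rho(y)$ and satisfies $0\leq Q_{y,\rho}\leq C\mu$. We denote its mass by $\norm{Q_{y,\rho}}$. Since $\nabla(b\,(x-y))=bI-\tilde b\,\hat r\otimes\hat r$, we have the identity of measures
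\begin{equation}\label{basic}
\p_\rho(\rho^{2-n}b)\,\mu=\rho^{1-n}\big[Q_{y,\rho}-\nabla\big(b\,(x-y)\big):T\big].
\end{equation}

\begin{prop}\label{prop:monot}
Let $(\mu,S)$ be admissible. If $\overline{B_\rho(y)}\subset\Omega\cap U$, then $\Phi_y'(\rho)\geq0$. If $y\in\p\Omega\cap B_{r_0}$ and $\rho\leq r_0$, then
\begin{equation}\label{monot}
\frac d{d\rho}\Big[e^{C\rho}\big(1+\Phi_y(\rho)\big)\Big]\geq\frac12\rho^{1-n}\norm{Q_{y,\rho}}.
\end{equation}
\end{prop}

\begin{proof}
The first claim follows from \eqref{zero} and \eqref{basic}. For the second, take $X=-b\,(x-y+A\rho^2\nu(y))$. On $\p\Omega\cap B_\rho(y)$ we have $\abs{(x-y)\cdot\nu(x)}\leq C\rho^2$. So if $A$ is large and then $r_0$ is small, we have $-X\cdot\nu\geq b\rho^2$ and $\abs X\leq2b\rho$ on $\p\Omega$. Thus \eqref{inward} holds with $\omega=4b$. As $\abs{\nabla b}\leq2\tilde b/\rho$, \eqref{adm} and \eqref{basic} give
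\[
\Phi_y'\geq\rho^{1-n}\norm{Q_{y,\rho}}-C\rho^{2-n}\int\tilde b\,d\mu-C.
\]
Now $\rho^{2-n}\int\tilde b\,d\mu=\rho\Phi_y'+(n-2)\Phi_y$, so that
\[
(1+C\rho)\Phi_y'\geq\rho^{1-n}\norm{Q_{y,\rho}}-C(1+\Phi_y).
\]
For $Cr_0\leq1$ this implies \eqref{monot}.
\end{proof}

\begin{lem}\label{lem:morrey}
Let $(\mu,S)$ be admissible. For $\rho\leq R\leq r_1$ and $x\in\overline\Omega\cap B_R$,
\begin{equation}\label{morrey}
\rho^{2-n}\mu(B_\rho(x))\leq C\big(R^{2-n}\mu(B_{6R})+R\big).
\end{equation}
Moreover $\Theta:=\lim_{\rho\to0}\Phi_0(\rho)$ exists, and $q(\rho):=\rho^{2-n}\norm{Q_{0,\rho}}\to0$ as $\rho\to0$.
\end{lem}

\begin{proof}
Let $y\in\p\Omega$ be nearest to $x$. If $\rho\geq d(x)$, then $B_\rho(x)\subset B_{2\rho}(y)$. By \eqref{monot}, the left side of \eqref{morrey} is then at most $C\Phi_y(4\rho)\leq C(\Phi_y(4R)+R)$, which proves \eqref{morrey}. Smaller radii reduce to $\rho=d(x)$ by interior monotonicity.

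By \eqref{monot}, $\Theta$ exists and $\int_0^{r_0}q(\sigma)\,d\sigma/\sigma<\infty$. Make the radius explicit in $b$ and $\tilde b$. We have $b_\sigma\geq b_\rho$ for $\sigma\geq\rho$, and $\int_{\rho/2}^{2\rho}\tilde b_\sigma\,d\sigma/\sigma=1$ on the support of $\tilde b_\rho$. Hence $q(\rho)\leq C\int_{\rho/2}^{2\rho}q(\sigma)\,d\sigma/\sigma\to0$.
\end{proof}

Taking $R=r_1$ in \eqref{morrey} and using the mass bound for large radii, we obtain
\begin{equation}\label{growth}
\mu(B_\rho(x))\leq C\rho^{n-2}\qquad\text{for all }x\in\overline\Omega\cap B_{r_1},\ \rho>0.
\end{equation}

\section{Small energy estimate}\label{s:estim}

Let $\pi$ be the nearest point projection from a small tubular neighborhood $\N_\delta$ onto $\N$, and let $z^\perp=z-\pi(z)$. Fix $\Pi\in C_c^\infty(\R^k;\R^k)$ equal to $\pi$ on $\N_\delta$. We abbreviate $e=e_\e(u)$. The first lemma is the splitting of \cite{CLR}, in a form that allows $u$ to leave $\N_\delta$.

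\begin{lem}\label{lem:split}
Every $\e$-solution satisfies
\begin{align}
\abs{\Delta\Pi(u)}&\leq Ce&&\text{in }\Omega\cap U,\label{tan}\\
u^\perp\cdot\Delta u^\perp&\geq\e^{-2}f(u)-C\abs{u^\perp}e&&\text{where }u\in\N_\delta.\label{nor}
\end{align}
If $\e>0$, then also $-\Delta e\leq Ce^2$ in $\Omega\cap U$.
\end{lem}

\begin{proof}
For $\e=0$, \eqref{tan} follows from the harmonic map equation and \eqref{nor} is trivial. Let $\e>0$. For $z\in\N_\delta$ put $H=\nabla^2f(\pi(z))$. Then
\[
f(z)=\tfrac12Hz^\perp\cdot z^\perp+O(\abs{z^\perp}^3),\qquad\nabla f(z)=Hz^\perp+O(\abs{z^\perp}^2).
\]
The matrix $H\geq0$ vanishes on $T_{\pi(z)}\N$. Its range is therefore normal, and $D\pi(z)$ annihilates it. By (f1), for $\delta$ small,
\[
c\abs{z^\perp}^2\leq f(z)\leq z^\perp\cdot\nabla f(z),\quad\abs{D\pi(z)\nabla f(z)}\leq Cf(z),\quad\nabla^2f(z)\geq-C\abs{z^\perp}I.
\]
On $\{\abs z\leq\Lambda\}\setminus\N_\delta$ we have $f\geq c$. So \eqref{tan} follows from
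\[
\Delta\Pi(u)=\e^{-2}D\Pi(u)\nabla f(u)+D^2\Pi(u)[\nabla u,\nabla u],
\]
and \eqref{nor} from $\Delta u^\perp=\e^{-2}\nabla f(u)-\Delta\pi(u)$. Finally,
\[
\Delta e=\abs{\nabla^2u}^2+\e^{-4}\abs{\nabla f(u)}^2+2\e^{-2}\nabla^2f(u)[\nabla u,\nabla u].
\]
Where $u\in\N_\delta$ we have $\abs{\nabla f(u)}\geq c\abs{u^\perp}$, so the last term is at least $-\e^{-4}\abs{\nabla f(u)}^2-C\abs{\nabla u}^4$. Elsewhere $\e^{-2}\leq Ce$, so it is at least $-Ce^2$.
\end{proof}

Next we recall the interior estimate. There is $\eta_0>0$ such that, if $B_s(x)\subset\Omega\cap U$ and $s^{2-n}\int_{B_s(x)}e\leq\eta_0$, then $u$ is smooth in $B_{s/2}(x)$ and
\begin{equation}\label{interior}
\sup_{B_{s/2}(x)}e\leq Cs^{-n}\int_{B_s(x)}e.
\end{equation}
For $\e=0$ this is Bethuel's regularity theorem for stationary maps \cite{Bethuel}, together with Schoen's estimate \cite[Theorem~2.2]{Schoen}. The proof of the latter uses only the inequality $-\Delta e\leq Ce^2$ and interior monotonicity. It therefore also covers $\e>0$, as in \cite{CS}.

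Let $\bar g$ be the harmonic function in $\Omega$ with boundary values $\chi_0g$, where $\chi_0\in C_c^\infty(U)$ is fixed and equals $1$ on $B_{2r_0}$. By Schauder theory $\norm{\bar g}_{C^1(\overline\Omega)}\leq C$. For $\e>0$ the next result is a local version of the small energy estimate of \cite{CLR}. We give a short proof that includes $\e=0$.

\begin{prop}\label{prop:small}
There is $\eta_1>0$ such that, if $R\leq r_1$ and an $\e$-solution satisfies
\[
R^{2-n}\int_{\Omega\cap B_{6R}}e+R\leq\eta_1,
\]
then $e\leq CR^{-2}$ in $\Omega\cap B_{R/8}$.
\end{prop}

\begin{proof}
Let $x\in\Omega\cap B_{R/2}$ and $s=d(x)$. By \eqref{morrey} and \eqref{interior}, $u$ is smooth in $B_{s/2}(x)$, with $\abs{\nabla u}\leq C\sqrt{\eta_1}/s$ there. Extend $u-\bar g$ by zero to $B_{2s}(x)\setminus\Omega$. Poincar\'e's inequality and \eqref{morrey} show that its mean square over $B_{2s}(x)$ is at most $C\eta_1$. Hence $\abs{u-\bar g}\leq C\sqrt{\eta_1}$ in $\Omega\cap B_{R/2}$.

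For $\eta_1$ small, $u$ thus takes values in $\N_\delta$ on this set. The map $Y=(\pi(u)-\bar g,u^\perp)$ satisfies $\abs Y\leq C\sqrt{\eta_1}$ and has zero trace on $\p\Omega\cap B_{R/2}$. By Lemma~\ref{lem:split},
\[
Y\cdot\Delta Y\geq\e^{-2}f(u)-C\abs Ye.
\]
Kato's inequality gives $\Delta\abs Y\geq-Ce$. Since $2\abs{\nabla Y}^2\geq\frac23\abs{\nabla u}^2-C$, we also have, for $\eta_1$ small,
\begin{equation}\label{convex}
\Delta\abs Y^2\geq e-C.
\end{equation}
So $W=\abs Y+C\abs Y^2$ is a bounded $H^1$ function with $\Delta W\geq-C$ and zero trace. The usual exterior ball barrier yields $\abs Y\leq W\leq Cd/R$ in $\Omega\cap B_{R/4}$.

Now let $x\in\Omega\cap B_{R/8}$ and $s=d(x)$. Testing \eqref{convex} with a cutoff function in $B_s(x)$ gives $\int_{B_{s/2}(x)}e\leq Cs^nR^{-2}$. We conclude by applying \eqref{interior} in $B_{s/2}(x)$, where the scaled energy is small by \eqref{morrey}.
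\end{proof}

Consider now $\e_j$-solutions $u_j$ with $0\leq\e_j\to0$. Along a subsequence, $u_j\rightharpoonup u$ in $H^1(\Omega\cap U)$, the associated pairs converge to an admissible pair $(\mu,S)$, and $\bar g_j$ converges uniformly to a harmonic map $\bar g$ with $\abs{\nabla\bar g}\leq C$. The map $u$ takes values in $\N$, equals $\bar g$ on $\p\Omega\cap B_{2r_0}$, and satisfies $\frac12\abs{\nabla u}^2dx\leq\mu$. We call $(u,\mu,S)$ a \emph{limit configuration}.

\begin{lem}\label{lem:limit}
There is $\eta_2>0$ such that every limit configuration has the following properties.
\begin{itemize}
\item[(a)] If $\zeta\in H_0^1(\Omega)$, $\psi\in C_c(U)$ and $\abs\zeta\leq\psi$, then
\[
\Big|\int_\Omega\nabla u^i\cdot\nabla\zeta\Big|\leq C\int\psi\,d\mu,\qquad i=1,\dots,k.
\]
\item[(b)] If $B_s(x)\subset\Omega\cap U$ and $\mu(B_s(x))\leq\eta_2s^{n-2}$, then in $B_{s/4}(x)$ the maps $u_j$ converge uniformly, and
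\[
S=\nabla u\otimes\nabla u\,dx,\qquad\mu=\tfrac12\abs{\nabla u}^2dx,\qquad\abs{\nabla u}^2\leq Cs^{-n}\mu(B_s(x)).
\]
\end{itemize}
\end{lem}

\begin{proof}
For (a), test \eqref{tan} with $\zeta$ and use that $\Pi(u_j)\rightharpoonup u$ in $H^1$.

For (b), apply \eqref{interior} in $B_{3s/4}(x)$. For large $j$ it gives
\[
e_{\e_j}(u_j)\leq Cs^{-n}\big(\mu(B_s(x))+o(1)\big)\quad\text{in }B_{3s/8}(x).
\]
Thus $\abs{u_j^\perp}=O(\e_j)$ there. By \eqref{tan}, $\pi(u_j)\to u$ in $C^1(B_{s/4}(x))$. By \eqref{nor},
\[
\tfrac12\Delta\abs{u_j^\perp}^2\geq\abs{\nabla u_j^\perp}^2+\e_j^{-2}f(u_j)-O(\e_j).
\]
Testing with a cutoff function shows that the first two terms on the right tend to zero in $L^1(B_{s/4}(x))$. All the claims follow.
\end{proof}

\section{Height estimate}\label{s:height}

This section is devoted to the main step.

\begin{prop}\label{prop:density}
If $\K(0)>0$, then every limit configuration has density $\Theta=0$ at the origin.
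\end{prop}

Fix a limit configuration and assume $\K(0)>0$, so that $\kappa_{n-1}(0)>0$. Near the origin, extend $d$ as the signed distance and set
\[
\phi=d-\tfrac12\kappa_{n-1}(0)\,d^2.
\]
For $r_0$ small, $\phi$ is smooth in $B_{2r_0}$, with $d/2\leq\phi\leq d$ on $\overline\Omega$, and $\nabla\phi=-\nu$ on $\p\Omega$. At the origin the eigenvalues of $-\nabla^2\phi$ are $\kappa_1,\dots,\kappa_{n-1},\kappa_{n-1}$. The trace of this matrix minus twice its largest eigenvalue is therefore $\K(0)$. Since $S\geq0$ and $\tr S\leq2\mu$, we get by continuity, for $r_0$ small,
\begin{equation}\label{curv}
\nabla^2\phi:T\leq-\tfrac12\K(0)\,\mu\quad\text{in }B_{2r_0}.
\end{equation}

For $y\in B_{r_0}$ and $\rho<r_0$ we define
\[
h_y(\rho)=\rho^{2-n}\int\phi\,b\,d\mu,\qquad h=h_0,\qquad a(x)=\int_{\abs{x-y}/\rho}^\infty t\beta(t)\,dt.
\]
The function $a$ is smooth and takes values in $[0,1]$. It vanishes outside $B_\rho(y)$ and is at least $c$ on $B_{\rho/2}(y)$. By \eqref{growth},
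\begin{equation}\label{hlinear}
0\leq h(\rho)\leq C\rho.
\end{equation}

\begin{lem}\label{lem:moment}
There is a nonnegative Radon measure $F$ on $B_{2r_0}$, carried by $\p\Omega$, such that
\begin{equation}\label{moment}
h_y'(\rho)=\rho^{1-n}\!\int\phi\,dQ_{y,\rho}+\rho^{3-n}\Big(\int a\,\nabla^2\phi:dT-\int a\,dF+\frac{\Lambda^2}2\int_{\p\Omega}a\Big).
\end{equation}
\end{lem}

\begin{proof}
For $\psi\in C_c^\infty(B_{2r_0})$ let
\[
\langle F,\psi\rangle=\int\nabla(\psi\nabla\phi):dT+\frac{\Lambda^2}2\int_{\p\Omega}\psi.
\]
If $\psi\geq0$, then $X=\psi\nabla\phi$ and $\omega=\psi$ satisfy \eqref{inward}. So $F$ is a nonnegative distribution, hence a measure. It is carried by $\p\Omega$ by \eqref{zero}.

Since $b\,(x-y)=-\rho^2\nabla a$, multiplying \eqref{basic} by $\phi$ gives
\[
h_y'(\rho)=\rho^{1-n}\int\phi\,dQ_{y,\rho}+\rho^{3-n}\int\phi\,\nabla^2a:dT.
\]
As $T$ is symmetric,
\[
\phi\,\nabla^2a:T=a\,\nabla^2\phi:T-\nabla(a\nabla\phi):T+\nabla(\phi\nabla a):T.
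\]
The last term has integral zero by \eqref{zero}, and \eqref{moment} follows.
\end{proof}

For a smooth solution, $F$ equals $\frac12\abs{\p_\nu u}^2$ up to a bounded function. We first use \eqref{moment} to bound $F$, and then, with varying centers, to locate the energy. Fix $R\leq r_1/8$ and put
\[
m=h(8R)+R^2,\qquad V(x)=m+R\int_{B_{2R}}\abs{x-y}^{3-n}\,dF(y),\qquad p=\frac{n-1}{n-2}.
\]
Note that
\begin{equation}\label{m}
R^2\leq m\leq CR,\qquad\int_{B_{4R}}d\,d\mu\leq CR^{n-2}m.
\end{equation}

\begin{lem}\label{lem:V}
We have
\begin{gather}
\int_{B_R}V^p\,d\mu\leq CR^{n-2}m^p,\label{VLp}\\
\int_{B_s(x)\cap B_R}d\,d\mu\leq Cs^{n-2}V(x)\quad\text{for }x\in\overline\Omega\cap B_R,\ s>0.\label{Vmaj}
\end{gather}
\end{lem}

\begin{proof}
Take $y=0$ and $\rho=4R$ in \eqref{moment}. By \eqref{growth} and \eqref{m}, every term other than the one containing $F$ is at most $Cm/R$ in absolute value. This includes $h'(4R)$, which we estimate by differentiating its definition. Hence
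\[
F(B_{2R})\leq CR^{n-4}m.
\]
Since $(n-3)p<n-2$, \eqref{growth} gives, for $y\in\p\Omega\cap B_{2R}$,
\[
\int_{B_R}\abs{x-y}^{(3-n)p}\,d\mu(x)\leq CR^{n-2+(3-n)p}.
\]
Now \eqref{VLp} follows from Minkowski's integral inequality.

Let $x\in\overline\Omega\cap B_R$ and $\rho\leq R$. Dropping the nonnegative terms in \eqref{moment} and using \eqref{growth}, we find
\[
h_x'(\rho)\geq-C\rho-\rho^{3-n}F(B_\rho(x))\geq-C\rho-\int_{B_{2R}}\abs{x-y}^{3-n}\,dF(y).
\]
Also $h_x(R)\leq Cm$. Integration gives $h_x(\rho)\leq CV(x)$, which implies \eqref{Vmaj} for $s\leq R/2$. For larger $s$ it follows from \eqref{m}.
\end{proof}

The next lemma shows that little of the first moment lies above the graph of a large multiple of $V$. We shall use the standard bounds for the Green function of $\Omega$ \cite[Theorem~3.3]{GW}:
\begin{equation}\label{green}
\begin{aligned}
0\leq G(x,y)&\leq C\min\{\abs{x-y}^{2-n},\ d(x)d(y)\abs{x-y}^{-n}\},\\
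\abs{\nabla_xG(x,y)}&\leq C\min\{\abs{x-y}^{1-n},\ d(y)\abs{x-y}^{-n}\}.
\end{aligned}
\end{equation}

\begin{lem}\label{lem:tail}
There are constants $K_0$ and $C$, independent of $R$, such that for all $\theta\in(0,1/4]$ and $K\geq K_0$ the set
\[
\G=\{x\in\Omega\cap B_{\theta R}\colon d(x)>KV(x)\}
\]
satisfies
\[
\int_\G d\,d\mu\leq C\big(\theta^{n+1}+K^{-1}\big)R^{n-2}m.
\]
\end{lem}

\begin{proof}
\textbf{Step 1.} \textit{There is no concentration on $\G$.}

Let $x\in\G$ and $s=d(x)$. Since $d\geq s/2$ on $B_{s/2}(x)$, \eqref{Vmaj} gives $\mu(B_{s/2}(x))\leq Cs^{n-2}/K$. For $K_0$ large, Lemma~\ref{lem:limit}(b) yields
\begin{equation}\label{good}
\mu=\tfrac12\abs{\nabla u}^2dx\quad\text{and}\quad\abs{\nabla u}^2\leq\frac C{Ks^2}\qquad\text{in }B_{s/8}(x).
\end{equation}

\textbf{Step 2.} \textit{Decomposition of $u$.}

Choose $\chi\in C_c^\infty(B_R)$ with $0\leq\chi\leq1$ and $\chi=1$ on $B_{R/2}$. Define $w\in H_0^1(\Omega;\R^k)$ by
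\[
\int_\Omega\nabla w^i\cdot\nabla\zeta=\int_\Omega\nabla u^i\cdot\nabla(\chi\zeta)\qquad\forall\zeta\in H_0^1(\Omega).
\]
Then $v=u-\bar g-w$ is harmonic in $\Omega\cap B_{R/2}$ and vanishes on $\p\Omega\cap B_{R/2}$. By Lemma~\ref{lem:limit}(a),
\begin{equation}\label{dual}
\Big|\int_\Omega\nabla w^i\cdot\nabla\zeta\Big|\leq C\int_{B_R}\psi\,d\mu\qquad\text{if }\zeta\in H_0^1(\Omega),\ \abs\zeta\leq\psi\in C(\overline\Omega).
\end{equation}

\textbf{Step 3.} \textit{The potential $w$ has small weighted energy on $\G$.}

Apply \eqref{dual} with $\zeta$ and $\psi$ the Green potentials of $\xi$ and $\abs\xi$, for arbitrary $\xi\in C_c^\infty(\Omega)$. This shows that
\[
\abs{w(x)}\leq C\int_{B_R}G(x,y)\,d\mu(y)\quad\text{for a.e. }x\in\Omega.
\]
Let $x\in\G$ and $s=d(x)$. By \eqref{green} and \eqref{good}, the ball $B_{s/8}(x)$ contributes at most $C/K$ to this integral. By \eqref{green} and \eqref{Vmaj}, the dyadic annuli outside it contribute at most
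\[
C\sum_{l\geq-3}s\,(2^ls)^{-n}(2^{l+1}s)^{n-2}V(x)\leq\frac{CV(x)}s\leq\frac CK.
\]
So $\abs w\leq t:=C/K$ a.e.\ on $\G$.

We now use the truncation argument of \cite{BG}, with a weight. Let $\tau\in H_0^1(\Omega)$ solve $-\Delta\tau=1$, so that $cd\leq\tau\leq Cd$. Let $\gamma(\sigma)=\max(-t,\min(\sigma,t))$, and let $\Gamma\geq0$ be its primitive vanishing at $0$. For $\zeta=\tau\gamma(w^i)$ we have $\abs\zeta\leq t\tau$ and
\begin{align*}
\int_\Omega\nabla w^i\cdot\nabla\zeta&=\int_{\{\abs{w^i}\leq t\}}\tau\abs{\nabla w^i}^2+\int_\Omega\nabla\tau\cdot\nabla\Gamma(w^i)\\
&=\int_{\{\abs{w^i}\leq t\}}\tau\abs{\nabla w^i}^2+\int_\Omega\Gamma(w^i).
\end{align*}
Hence \eqref{dual} and \eqref{m} give
\begin{equation}\label{w}
\int_\G d\,\abs{\nabla w}^2dx\leq CK^{-1}R^{n-2}m.
\end{equation}

\textbf{Step 4.} \textit{Gradient bound for $v$.}

Since $d(x)\leq d(y)+\abs{x-y}$, \eqref{green} implies
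\[
d(x)\abs{\nabla_xG(x,y)}\leq Cd(y)\abs{x-y}^{1-n}.
\]
Let $Z\in C_c^\infty(\Omega\cap B_R;\R^n)$ with $\abs Z\leq d$, and let $\zeta\in H_0^1(\Omega)$ solve $\Delta\zeta=\diver Z$. Then $\zeta(y)=\int\nabla_xG(x,y)\cdot Z(x)\,dx$, so $\abs\zeta\leq CRd$. Moreover $\int\nabla w^i\cdot Z=\int\nabla w^i\cdot\nabla\zeta$. Taking the supremum over $Z$ in \eqref{dual}, we obtain
\[
\int_{\Omega\cap B_R}d\,\abs{\nabla w}\leq CR^{n-1}m.
\]
Set $L=(m/R^3)^{1/2}$. By \eqref{m}, $L\geq1$ and $m/R^2\leq CL$. By \eqref{m} and the Cauchy-Schwarz inequality, $\int_{\Omega\cap B_R}d\abs{\nabla u}\leq CR^{n+1}L$. Therefore $\int_{\Omega\cap B_{R/2}}d\abs{\nabla v}\leq CR^{n+1}L$, and H\"older's inequality gives
\[
\int_{\Omega\cap B_{R/2}}\abs{\nabla v}^{1/3}\leq C(R^{n+1}L)^{1/3}\Big(\int_{\Omega\cap B_{R/2}}d^{-1/2}\Big)^{2/3}\leq CR^nL^{1/3}.
\]
As $v$ is harmonic with zero boundary values, $\nabla v$ satisfies the local $L^2$--$L^\infty$ estimate on all balls in $B_{R/2}$, up to $\p\Omega$. By the standard absorption argument the exponent $2$ can be replaced by any positive number. Thus
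\begin{equation}\label{v}
\abs{\nabla v}\leq CL\quad\text{in }\Omega\cap B_{R/4}.
\end{equation}

\textbf{Step 5.} \textit{Conclusion.}

By \eqref{good} and \eqref{v}, on $\G$ we have $\mu\leq C(\abs{\nabla w}^2+L^2)\,dx$. The lemma follows from \eqref{w} and from
\[
\int_{\Omega\cap B_{\theta R}}d\,L^2\leq C\theta^{n+1}R^{n-2}m.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:density}]
Suppose that $\Theta>0$. Let $\theta\in(0,1/4]$, to be chosen, and write $\rho=\theta R$ and $Q=Q_{0,\rho}$. The constants $c,C$ below do not depend on $\theta$, $K$ or $\rho$.

\textbf{Step 1.} \textit{A differential inequality.}

On $(\overline\Omega\cap B_\rho)\setminus\G$ we have $\phi\leq KV$. Recall that $Q\leq C\mu$ and $\norm Q\leq q(\rho)R^{n-2}$. By Lemma~\ref{lem:tail}, H\"older's inequality and \eqref{VLp},
\begin{align*}
\int\phi\,dQ&\leq C\int_\G d\,d\mu+K\Big(\int V^p\,dQ\Big)^{1/p}\norm Q^{1/(n-1)}\\
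&\leq C\big(\theta^{n+1}+K^{-1}+Kq(\rho)^{1/(n-1)}\big)R^{n-2}m.
\end{align*}
Take $K=\max(K_0,\theta^{-n-1})$. Since $q(\rho)\to0$, the bracket is at most $3\theta^{n+1}$ once $\rho$ is small, depending on $\theta$. With $\lambda=8/\theta$ this reads
\[
\rho^{1-n}\int\phi\,dQ\leq C\theta^3\,\frac{h(\lambda\rho)}\rho+C\theta\rho.
\]
For small $\rho$ we also have $\int a\,d\mu\geq c\,\mu(B_{\rho/2})\geq c\,\Theta\rho^{n-2}$. Inserting these bounds, \eqref{curv} and $F\geq0$ in \eqref{moment}, we get
\[
h'(\rho)\leq C\theta^3\,\frac{h(\lambda\rho)}\rho+\big(C\theta+C\rho-c\,\K(0)\Theta\big)\rho.
\]
Now fix $\theta$ so small that $C\theta^3\leq1/(2\lambda^2)$ and $C\theta\leq c\,\K(0)\Theta/2$. Integrating from $0$, which \eqref{hlinear} allows, we find $c_1,\rho_1>0$ such that
\begin{equation}\label{ode}
h(\rho)\leq\frac1{2\lambda^2}\int_0^{\lambda\rho}h(s)\,\frac{ds}s-c_1\rho^2\qquad\text{for }0<\rho\leq\rho_1.
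\end{equation}

\textbf{Step 2.} \textit{Contradiction.}

For $\sigma>0$, the number
\[
A_\sigma=\sup_{0<\rho\leq\lambda\rho_1}\frac{h(\rho)}{\rho^2+\sigma\rho}
\]
is finite by \eqref{hlinear}. For $\rho\leq\rho_1$, \eqref{ode} gives $h(\rho)\leq\frac12A_\sigma(\rho^2+\sigma\rho)$. For $\rho\geq\rho_1$, \eqref{hlinear} gives $h(\rho)\leq C\rho^2/\rho_1$. Hence $A_\sigma\leq C/\rho_1$ for every $\sigma$.

Letting $\sigma\to0$, we see that $A=\limsup_{\rho\to0}h(\rho)/\rho^2$ is finite. Dividing \eqref{ode} by $\rho^2$ now gives $A\leq A/4-c_1$. This is impossible, since $A\geq0$.
\end{proof}

\section{Proofs of Theorems~\ref{thm:main} and~\ref{thm:global}}\label{s:proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $x_0=0$. If the theorem fails, there are $\e_j$-solutions $u_j$ satisfying \eqref{Lambda} with
\[
\norm{e_{\e_j}(u_j)}_{L^\infty(\Omega\cap B_{1/j})}>j.
\]
We must have $\e_j\to0$. Otherwise $\Delta u_j$ would be bounded along a subsequence, and linear theory would bound $u_j$ in $C^1$ near the origin.

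Pass to a limit configuration. By Proposition~\ref{prop:density}, $\Theta=0$. So there is $R\leq r_1$ with $R^{2-n}\mu(\overline{B_{6R}})+R<\eta_1$. For large $j$, Proposition~\ref{prop:small} then gives $e_{\e_j}(u_j)\leq CR^{-2}$ in $\Omega\cap B_{R/8}$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:global}]
(i) Since $x\cdot\nu\geq c$ on $\p\Omega$, we may use \eqref{statio} with $X=-x$ and $\omega$ constant on $\overline\Omega$. This gives the Pohozaev bound
\[
(n-2)E_\e(u)\leq\int_\Omega\tr T_\e(u)\leq C\int_{\p\Omega}\abs{\nabla_{\p\Omega}g}^2.
\]
If $\e>0$, then by (f2) the function $\abs u^2$ is subharmonic where it is large, so $\abs u\leq C$. If $\e=0$ this bound is trivial. Thus \eqref{Lambda} holds, and we cover $\p\Omega$ by finitely many balls given by Theorem~\ref{thm:main}.

(ii) It suffices to prove the claim along a subsequence that defines a limit configuration $(u_\star,\mu,S)$. By (i), $\mu$ has bounded density with respect to Lebesgue measure in $\{d<\delta_0\}$. In particular $\mu(\p\Omega)=0$. By Lemma~\ref{lem:limit}(b), the measure $T-T_0(u_\star)\,dx$ has compact support in $\Omega$. It is divergence free, by \eqref{zero} and the stationarity of $u_\star$. Testing it with the field $x$ gives
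\[
(n-2)\Big(\mu(\Omega)-\frac12\int_\Omega\abs{\nabla u_\star}^2\Big)+2P(\Omega)=0.
\]
Both terms are nonnegative, so $\mu=\frac12\abs{\nabla u_\star}^2dx$. Hence $E_{\e_j}(u_j)\to E_0(u_\star)$, and the convergence is strong in $H^1$.

Lemma~\ref{lem:limit}(b) now applies in a small ball around each point of $\Omega\setminus\sing(u_\star)$, and gives uniform convergence near that point. Near $\p\Omega$, uniform convergence follows from (i) and the Arzel\`a-Ascoli theorem.
\end{proof}

\section{Proof of Theorem~\ref{thm:sharp}}\label{s:sharp}

We concentrate energy along the fibers of a polynomial harmonic morphism; see \cite{BW} for background on such maps. The second fundamental form of the fibers is prescribed by the following lemma.

\begin{lem}\label{lem:nilp}
Every real symmetric traceless $l\times l$ matrix $A$ is the real part of a complex symmetric nilpotent matrix $M$.
\end{lem}

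\begin{proof}
There is a unit vector $e_1$ with $Ae_1\cdot e_1=0$. By induction, $A$ has zero diagonal in some real orthonormal basis $(e_j)$. For $j\leq l/2$ set $\xi_j=(e_{2j-1}+ie_{2j})/\sqrt2$ and $\xi_{l+1-j}=\bar\xi_j$. If $l$ is odd, set $\xi_{(l+1)/2}=e_l$. In this unitary basis $A$ still has zero diagonal. So $A=A_++A_-$, with $A_+$ strictly upper and $A_-$ strictly lower triangular in the basis $(\xi_j)$.

Since $A$ is Hermitian, $A_+^*=A_-$. Since $A$ is real and conjugation reverses the order of the basis, $\overline{A_+}=A_-$. Hence $A_+^T=A_+$, and $M=2A_+$ has the required properties.
\end{proof}

Choose coordinates $x=(y,x_{n-1},x_n)$, with $y\in\R^{n-2}$, in which $x_0=0$ and $\Omega$ is given near $0$ by
\[
x_n>\frac12\sum_{j<n}\kappa_jx_j^2+O\big(\abs y^3+\abs{x_{n-1}}^3\big).
\]
Let $\bar\kappa=\K(0)/(n-2)$, and apply Lemma~\ref{lem:nilp} to
\[
A=\bar\kappa I-\operatorname{diag}(\kappa_1,\dots,\kappa_{n-2}).
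\]
In the flat case take $M=0$. With $z=x_n+ix_{n-1}$, define
\[
\varphi=z+\tfrac12\,y^TM(\bar z)y,\qquad M(\zeta)=M\big(I+\tfrac12\zeta M\big)^{-1}.
\]
The matrix $M(\zeta)$ is symmetric, nilpotent and polynomial in $\zeta$, and $M'(\zeta)=-\frac12M(\zeta)^2$. Therefore
\begin{align*}
\Delta\varphi&=4\varphi_{z\bar z}+\tr M(\bar z)=0,\\
\sum_j(\p_j\varphi)^2&=4\varphi_z\varphi_{\bar z}+y^TM(\bar z)^2y=0.
\end{align*}

Let $U$ be a ball about $0$, so small that $(\varphi,y)$ is a diffeomorphism near $\overline U$. We claim that, for $U$ small, $\varphi$ takes no positive real value on $\p\Omega\cap\overline U$. In the flat case this is clear. Otherwise $\bar\kappa<0$. At a boundary point where $\varphi$ is real we have $\abs{x_{n-1}}\leq C\abs y^2$, hence $\abs z\leq C\abs y^2$. It follows that
\[
\varphi=x_n+\tfrac12y^TAy+O(\abs y^4)=\tfrac12\bar\kappa\abs y^2+O(\abs y^3)\leq0,
\]
which proves the claim.

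Let $\Sigma\colon\C\cup\{\infty\}\to\mathbb S^2$ be the inverse stereographic projection. In the coordinate $w=\Sigma^{-1}(u)$, the harmonic map equation reads $(1+\abs w^2)\Delta w=2\bar w\sum_j(\p_jw)^2$. So for all $t_j,\lambda_j>0$ the maps
\[
u_j=\Sigma\Big(\frac{\varphi-t_j}{\lambda_j}\Big)
\]
are smooth and harmonic in $U$, and
\[
\abs{\nabla u_j}^2=\frac{4\lambda_j^2\abs{\nabla\varphi}^2}{(\lambda_j^2+\abs{\varphi-t_j}^2)^2}.
\]
Integrating in the coordinates $(\varphi,y)$ shows that their energies are bounded.

Let $t_j\downarrow0$. By the claim, $\abs{\varphi-t_j}$ has a positive minimum on $\p\Omega\cap\overline U$. We may thus let $\lambda_j\to0$ so fast that $u_j\to\Sigma(\infty)$ in $C^2(\p\Omega\cap U)$. At the points $x_j=(0,0,t_j)\in\Omega$ we have $\varphi=t_j$, and so $\abs{\nabla u_j(x_j)}\geq c/\lambda_j\to\infty$.\qed

\end{document}
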